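\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newcommand\A{\mathbf A}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\FF{\mathbb F}
\newcommand\PP{\mathbb P}
\newcommand\Gm{\mathbb G_{\mathrm m}}
\newcommand\OO{\mathcal O}
\newcommand\cV{\mathcal V}
\newcommand\cC{\mathcal C}
\newcommand\cY{\mathcal Y}
\newcommand\cN{\mathcal N}
\DeclareMathOperator\Br{Br}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Alb{Alb}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\dlog{dlog}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\cl{cl}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{terminology}{Terminology}
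\newtheorem*{propF}{Property $(\mathrm F)$}
\numberwithin{equation}{section}

\begin{document}

\title[The fibration method without rational connectedness]
{On the fibration method for rational points without rational connectedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the fibration theorems of Wei and of Harpaz, Wei and Wittenberg from rationally connected fibers to all fibers with no nontrivial abelian \'etale cover over the algebraic closure. No assumption is made on their Brauer groups or their $2$-forms. An example shows that the result is already false for fibers with fundamental group of order $2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth, proper and geometrically integral variety over a number field $k$, and let $f:X\to\PP^1_k$ be a dominant morphism with integral geometric generic fiber $X_{\bar\eta}$. Suppose that rational points are dense in the Brauer--Manin sets of the smooth fibers. The fibration method aims to deduce the same property for $X$.

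Brauer--Manin obstructions in the fibers were first handled by Harari \cite{Har94,Har97}, for fibrations with at most one non-split fiber, lying over a rational point. Harpaz and Wittenberg \cite[\S9]{HW} allowed any number of non-split fibers, under a conjecture on values of polynomials. Wei \cite[Theorem 1.2]{Wei} showed that an arithmetic assumption on the non-split fibers alone is enough, and this was developed by Harpaz, Wei and Wittenberg \cite{HWW}.

These arguments all produce an adelic point of a fiber $X_c$ which is orthogonal to a finite group of Brauer classes chosen in advance. They conclude because this group can be chosen to generate $\Br(X_c)/\Br(k)$, for $c$ in a Hilbert subset, when
\begin{equation}\label{eq:old}
H^1(X_{\bar\eta},\QQ/\ZZ)=0\quad\text{and}\quad H^2(X_{\bar\eta},\OO_{X_{\bar\eta}})=0
\end{equation}
(see \cite[Proposition 4.1, Lemma 8.6]{HW}). Rationally connected varieties satisfy \eqref{eq:old}. The second condition excludes K3 surfaces, all smooth surfaces of degree $\geq4$ in $\PP^3$ and all hyperk\"ahler varieties. We remove this condition, and we show that the first one cannot be removed.

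\medskip
A fiber is \emph{split} if it has a geometrically integral open subscheme. Assume that every fiber of $f$ has a component of multiplicity $1$, and choose the coordinate $t$ so that the fiber at $\infty$ is smooth. Let $P_1(t),\dots,P_n(t)$ be the monic irreducible polynomials of the closed points with non-split fiber. The \emph{rank} of $f$ is $\sum\deg P_i$. Put $k_i=k[t]/(P_i)$ and let $a_i\in k_i$ be the class of $t$. Fix a component of multiplicity $1$ over $P_i=0$, and let $L_i$ be the algebraic closure of $k_i$ in its function field.

For $b_i\in k_i^*$, consider the equations
$$b_i(\lambda-a_i\mu)=N_{L_i/k_i}(\mathbf z_i),\qquad 1\leq i\leq n,$$
where $(\lambda,\mu)\in\mathbb A^2_k\setminus\{(0,0)\}$, and $\mathbf z_i\in R_{L_i/k}\mathbb A^1$ avoids the singular locus of $R_{L_i/k}\mathbb A^1\setminus R_{L_i/k}\Gm$. They define a \emph{variety $W$ associated to the pairs $(P_i,L_i)$}.

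The \emph{hypothesis $(\mathrm H_1)$ for $P_1,\dots,P_n$} is the following consequence of Schinzel's hypothesis. For every large enough finite set $S$ of places, any point of $\prod_{v\in S}\PP^1(k_v)$ can be approximated by points $[\lambda:\mu]$ with $\lambda,\mu\in\OO_S$, at which each homogenized polynomial $P_i(\lambda,\mu)$ generates a maximal ideal of $\OO_S$.

Our main result is the following (see Theorem \ref{thm:F}).

\begin{theorem}\label{thm:main}
Let $X$ be a smooth, proper and geometrically integral variety over a number field $k$. Let $f:X\to\PP^1_k$ be a dominant morphism with geometrically integral generic fiber, such that every fiber has a component of multiplicity $1$ and
$$H^1(X_{\bar\eta},\QQ/\ZZ)=0.$$
Assume one of the following conditions:
\begin{enumerate}[i)]
\item every variety $W$ associated to the pairs $(P_i,L_i)$ satisfies strong approximation off $v_0$, for almost all finite places $v_0$;
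\item the hypothesis $(\mathrm H_1)$ holds for $P_1,\dots,P_n$, and every $L_i/k_i$ is cyclic.
\end{enumerate}
Then, for every Hilbert subset $H\subset\PP^1_k$,
\begin{equation}\label{eq:dense}
\bigcup_{c\in H(k)}X_c(\A_k)^{\Br(X_c)}\quad\text{is dense in}\quad X(\A_k)^{\Br(X)}.
\end{equation}
In particular, if $X_c(k)$ is dense in $X_c(\A_k)^{\Br(X_c)}$ for all $c\in H(k)$, then $X(k)$ is dense in $X(\A_k)^{\Br(X)}$.
\end{theorem}

When $X_{\bar\eta}$ is rationally connected, the geometric assumptions are automatic and we recover \cite[Theorem 1.2]{Wei}. The theorem now applies to all simply connected fibers. For K3 surfaces, the density of $X_c(k)$ in the Brauer--Manin set is a conjecture of Skorobogatov \cite{Sko09}. We assume nothing about the monodromy of $f$ or the singularities of its fibers. We use neither the Tate conjecture nor the finiteness of $\Br(X_c)/\Br(k)$.

We do not remove the arithmetic assumption. It enters only through Property $(\mathrm F)$ of \S\ref{sec:global}, which also follows from Conjecture $\mathrm F_+$ of \cite{HWW}. So every known case of that conjecture gives an unconditional result. For a base of higher dimension, see Corollary \ref{cor:Pn}.

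\begin{theorem}\label{thm:uncond}
The conclusions of Theorem \ref{thm:main} hold without i) or ii) in each of the following cases:
\begin{enumerate}[(1)]
\item $\mathrm{rank}(f)\leq2$;
\item $\mathrm{rank}(f)=3$ and every $L_i/k_i$ is quadratic;
\item $k=\QQ$ and every $P_i$ has degree $1$;
\item $k=\QQ$, $n=1$, $\deg P_1=3$ and $L_1/k_1$ is cyclic.
\end{enumerate}
\end{theorem}

One might hope to drop the condition on $H^1(X_{\bar\eta},\QQ/\ZZ)$ as well, or at least to allow a finite group. This is impossible.

\begin{theorem}\label{thm:counter}
There are a smooth, projective and geometrically integral variety $X$ over $\QQ$ and a morphism $f:X\to\PP^1_\QQ$ with geometrically integral generic fiber such that:
\begin{enumerate}[(1)]
\item every fiber of $f$ is split;
\item $\pi_1(X_{\bar\eta})=\ZZ/2$, and $H^i(X_{\bar\eta},\OO_{X_{\bar\eta}})=0$ for all $i>0$;
\item $X_c(\A_\QQ)^{\Br(X_c)}=\emptyset$ for every $c\in\PP^1(\QQ)$ with smooth fiber;
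\item $X(\QQ)=\emptyset$ and $X(\A_\QQ)^{\Br(X)}\neq\emptyset$.
\end{enumerate}
\end{theorem}

To prove Theorem \ref{thm:main}, we do not try to compute $\Br(X_c)$. We show that the classes which we cannot control are orthogonal to the adelic points that the fibration method produces. For one prime $\ell$, Serre's form of Hilbert's irreducibility theorem controls the $\ell$-primary classes up to a divisible group, and $p$-adic Hodge theory shows that the divisible group gives no obstruction. A Hilbert subset handles only finitely many $\ell$ in this way, so the large $\ell$ need another argument. The difficulty is at the places $v$ where $c$ meets a singular fiber. These places depend on $c$, the order of contact is unbounded, and $v$ may divide $\ell$.

In \S\ref{sec:local} we treat these places. For a semistable family, we show that all classes of order prime to a fixed integer are constant on the local points which reduce to the smooth locus of the family. In \S\ref{sec:global} we remove from $X$ a closed subset of codimension $\geq 2$, so that all integral points become points of this kind. This does not change $\Br(X)$, and the known fibration theorems apply to the open variety. Theorem \ref{thm:counter} is proved in \S\ref{sec:counter}.

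\begin{terminology}
We write $\A_k$ for the ad\`ele ring of $k$, $\OO_S$ for the ring of $S$-integers and $\OO_v$ for the ring of integers of $k_v$. For $B\subset\Br(Y)$, the set $Y(\A_k)^B$ consists of the adelic points $(y_v)$ with $\sum_v\inv_vA(y_v)=0$ for all $A\in B$. The value of $A$ on a zero-cycle $z$ is written $A(z)$. A bar over a variety denotes extension to an algebraic closure, and $M\{\ell\}$ is the $\ell$-primary torsion of an abelian group $M$. A \emph{Hilbert subset} of $\PP^r_k$ is the set of points of a dense open subset above which finitely many given connected finite \'etale covers have connected fibers. For a variety $D$ over a finite field, $\chi\in H^1(D,\QQ/\ZZ)$ and a closed point $P$, we write $\chi(P)$ for the value of $\chi$ on the Frobenius at $P$, and we extend this linearly to zero-cycles. If $D$ is proper, this value depends only on the rational equivalence class.
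\end{terminology}

\section{Brauer classes near a semistable fiber}\label{sec:local}

Let $C$ be a smooth projective curve and $V$ a smooth projective variety over $k$. Let $g:V\to C$ be a flat morphism whose geometric fibers are connected, of dimension $d$, and are reduced divisors with strict normal crossings. Assume that the smooth geometric fibers have $H^1(-,\QQ/\ZZ)=0$. Fix a projective model $g:\cV\to\cC$ over $\OO_k[1/N_0]$.

\begin{prop}\label{prop:local}
For every $e\geq1$ there is a multiple $N$ of $N_0$ with the following property. Let $v\nmid N$ be a finite place, and let $K$ be a finite extension of $k_v$ of absolute ramification index at most $e$. Let $b\in C(K)=\cC(\OO_K)$ have smooth fiber $Y=V_b$. If $x,y\in Y(K)$ reduce to smooth points of $g$, then $A(x)=A(y)$ for every $A\in\Br(Y)$ of order prime to $N$.
\end{prop}

\begin{remark}
For good reduction, statements of this kind are due to Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk} away from the residue characteristic, and to Bright and Newton \cite[Theorem D]{BN} in general. The use of curves in the special fiber and of vanishing cycles to study the Brauer pairing goes back to \cite{CTSa,SS,EW}. What we need is that $N$ is independent of $b$, however close $b$ is to a singular fiber.
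\end{remark}

We begin by choosing $N$. If $d\leq1$, then $Y$ is a point or a projective line, so we assume $d\geq2$. We may replace $k$ by a finite extension $k'$. Indeed, this replaces $K$ by an extension of degree at most $[k':k]$, and we can increase $e$ and take $N$ divisible by $[k':k]!$. Thus we assume that $C$ is geometrically connected, that the singular fibers lie over rational points, and that their components are geometrically irreducible and have rational points.

Let $V_0=\bigcup_{i\in I}D_i$ be a singular fiber, and embed $k$ in $\mathbb C$. The smooth fibers have no rational cohomology in degrees $1$ and $2d-1$. By the Clemens--Schmid exact sequence \cite{Cle}, we have $H^1(V_0,\QQ)=0$, and the map of Betti cohomology groups
\begin{equation}\label{eq:CS}
H^{2d-1}_{V_0}(V,\ZZ)\longrightarrow H^{2d-1}(V_0,\ZZ)
\end{equation}
has finite cokernel.

Let $w_{ij}$ be the degree of $D_i\cap D_j$ in a fixed projective embedding. Since $V_0$ is connected, the vectors
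\begin{equation}\label{eq:lap}
r_i=\sum_{j\neq i}w_{ij}([j]-[i])\in\ZZ^I
\end{equation}
span a subgroup of finite index of the group $\ZZ^I_0$ of vectors of sum zero.

Cut $V_0$ by $d-2$ general hyperplanes. We get smooth surfaces $S_i\subset D_i$ and smooth curves $C_{ij}=S_i\cap S_j$, the latter possibly empty or disconnected. Define
$$\psi:\prod_i\Pic^0(S_i)\to\prod_i\Alb(D_i),\qquad
(\mathcal L_i)_i\mapsto\Big(\sum_{j\neq i}(\mathcal L_i-\mathcal L_j)|_{C_{ij}}\Big)_i .$$
This is an isogeny. To see this, let $r:\prod\Pic^0(S_i)\to\prod_{i<j}\Pic^0(C_{ij})$ be the difference of the restriction maps. By the weak Lefschetz theorem, the kernel of $r$ on rational homology is the kernel of $\bigoplus H^1(D_i,\QQ)\to\bigoplus H^1(D_i\cap D_j,\QQ)$. This is the weight $1$ graded piece of $H^1(V_0,\QQ)=0$. So $r$ has finite kernel. As $\Alb(S_i)=\Alb(D_i)$, the map $\psi$ is, up to sign, the pullback by $r$ of the principal polarization of a product of Jacobians.

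We take $N$ divisible by $(e+1)!$ and such that the following conditions hold over $\OO_k[1/N]$.
\begin{enumerate}[a)]
\item $\cV$ and $\cC$ are smooth, and $g$ is smooth away from finitely many disjoint sections of $\cC$. The inverse image of each of these sections is a relative reduced divisor with strict normal crossings, whose components have geometrically connected fibers. The chosen linear sections stay transversal to all strata.
\item For each singular fiber, $N$ is divisible by the order of the cokernel of \eqref{eq:CS} and by the index of $\sum\ZZ r_i$ in $\ZZ_0^I$.
\item For each singular fiber, $\psi$ extends to an isogeny between the relative Picard and Albanese abelian schemes, of degree dividing $N$. The relative $\Pic^\tau$ of each $D_i$ is an extension of a finite \'etale group of order dividing $N$ by an abelian scheme.
\item Let $\omega^1$ be the vector bundle of relative logarithmic differentials of $g$. Every fiber $V_s$ of $\cV\to\cC$ satisfies $H^0(V_s,\omega^1)=H^1(V_s,\OO)=0$.
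\end{enumerate}
Condition d) holds in characteristic $0$, because logarithmic Hodge numbers are constant in a semistable family \cite[Theorem 2.11]{Ste}. It spreads out by semicontinuity.

Now fix $K,b,x,y$ as in Proposition \ref{prop:local}. Let $p$ be the residue characteristic and $s$ the reduction of $b$. We may assume $A\in\Br(Y)\{\ell\}$ with $\ell\nmid N$. If $V_s$ is smooth, then $H^1(\overline V_s,\QQ/\ZZ)=0$, since specialization is surjective on fundamental groups.

\begin{lemma}\label{lem:tame}
If $\ell\neq p$, then $A(x)=A(y)$.
\end{lemma}

\begin{proof}
Put $\Lambda=\ZZ/\ell^m$, where $\ell^mA=0$. Then $A$ lifts to $H^2(Y,\Lambda(1))$, so it is enough to show that $x$ and $y$ have the same class in $H^{2d}(Y,\Lambda(d))$. Let $\FF$ be the residue field of $K$. If $V_s$ is smooth, these classes come from $H^{2d}(\cV_{b},\Lambda(d))=H^{2d}(V_s,\Lambda(d))$, where $\cV_b$ is the model over $\OO_K$. This group is $\Lambda$, via the degree, because $H^{2d-1}(\overline V_s,\Lambda)=0$.

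Suppose that $V_s$ is singular. Let $R$ be the henselization of $\cC_{\OO_K}$ at $s$, and let $t\in R$ be an equation of the section in a) through $s$. The point $b$ is a surjection $R\to\OO_K$ which does not kill $t$. By smoothness, $x$ and $y$ lift along this surjection to $R$-points of the smooth locus of $\cV_R\to\Spec R$. Let $\gamma\in H^{2d}(\cV_R,\Lambda(d))$ be the difference of their classes, and let $i:\cV_0\to\cV_R$ be the divisor $t=0$. As $Y$ maps to the complement of $\cV_0$, it suffices to show that $\gamma$ lies in the image of
\begin{equation}\label{eq:supp}
H^{2d}_{\cV_0}(\cV_R,\Lambda(d))\longrightarrow H^{2d}(\cV_R,\Lambda(d))=H^{2d}(\cV_0,\Lambda(d)).
\end{equation}

Let $h:\cV_0\to\Spec R/(t)=\Spec\OO_K$ be the projection. The map \eqref{eq:supp} is induced by $Rh_*Ri^!\Lambda(d)\to Rh_*\Lambda(d)$. The strata of $\cV_0$ are smooth and proper over $\OO_K$. So both complexes have locally constant cohomology sheaves, by Mayer--Vietoris and relative purity. In degree $2d-1$ the map is surjective on the geometric generic stalk, by b) and because $H^{2d}(V_0,\ZZ)$ is torsion-free. It is therefore surjective on the geometric special stalk. Now consider the exact sequence
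$$0\to H^1(\FF,H^{2d-1}(\overline V_s,\Lambda(d)))\to H^{2d}(\cV_0,\Lambda(d))\to\Lambda^I .$$
Since $H^1(\FF,-)$ is right exact, the left term lies in the image of \eqref{eq:supp}. The image also contains the product of the class of the $i$-th component of $\cV_0$ with $c_1(\OO(1))^{d-1}$, and this product maps to $r_i\in\Lambda^I$. The image of $\gamma$ in $\Lambda^I$ has sum zero, so it is a combination of the $r_i$ by b). This proves the lemma.
\end{proof}

For the rest of this section, $\ell=p$. Let $L=K(\mu_p)$, with uniformizer $\pi$ and residue field $\FF$. Let $\cY=\cV\times_{\cC}\Spec\OO_L$, with special fiber $Y_0$. From now on $D_i,S_i,C_{ij}$ denote the reductions over $\FF$.

We need a regular model $\sigma:\cY'\to\cY$. If $Y_0$ is smooth, take $\cY'=\cY$. Otherwise $\cY$ is locally smooth over a scheme $x_0\cdots x_r=\pi^\nu$, where $\nu=\ord_Lt(b)$ and $t$ is as in the last proof. Order $I$, and cut each simplex $\{u_0+\dots+u_r=\nu,\ u_i\geq0\}$ by the hyperplanes $u_i+u_{i+1}+\dots+u_j\in\ZZ$. This triangulation is unimodular and compatible with faces. By \cite[\S\S9--11]{Kat} it defines a proper log \'etale morphism $\sigma:\cY'\to\cY$ with $R\sigma_*\OO=\OO$. The scheme $\cY'$ is regular, and its special fiber $Y'$ is reduced with strict normal crossings. Over the smooth locus of $\cY$, the map $\sigma$ is an isomorphism. Where exactly two components meet, it is the pullback of the minimal resolution of $x_0x_1=\pi^\nu$.

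The logarithmic differentials $\omega^q$ of $Y'$ are the pullbacks of those of $Y_0$. By d) and the projection formula,
\begin{equation}\label{eq:van}
H^0(Y',\omega^1)=H^1(Y',\OO)=0,\qquad H^0(Y',\omega^2)=H^0(Y_0,\omega^2).
\end{equation}
Let $j:Y_L\to\cY'$ be the inclusion. Since $\cY'$ is regular, $R^1j_*\Gm=0$. Hence $H^2(\cY',j_*\Gm)$ is the kernel of $\Br(Y_L)\to H^0(Y',R^2j_*\Gm)$, and the $p$-torsion of $R^2j_*\Gm$ is $R^2j_*\mu_p$.

We recall the theorem of Bloch--Kato and Hyodo (\cite{BK86}, \cite{Hyo}; see also \cite[\S3.3]{Sat}). Put $a=\ord_L(p)/(p-1)$ and $M=R^2j_*\mu_p^{\otimes2}|_{Y'}$. Let $U^0=M$. For $m\geq1$, let $U^m$ be generated by the symbols $\{1+\pi^mu,w\}$ with $u\in\OO_{\cY'}$ and $w\in j_*\Gm$. Then $U^m=0$ for $m\geq pa$, and there are exact sequences
\begin{align*}
&0\to\omega^1_{\log}\to\gr^0\to\omega^2_{\log}\to0,\\
&0\to\OO/\OO^p\to\gr^m\to\omega^1/d\OO\to0&&(0<m<pa,\ p\nmid m),\\
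&0\to\OO/\OO^p\to\gr^m\to\omega^1/\ker d\to0&&(0<m<pa,\ p\mid m).
\end{align*}
Here $\OO=\OO_{Y'}$, $\OO^p=\ker(d:\OO\to\omega^1)$ and $\omega^q_{\log}\subset\omega^q$. For $m>0$ the maps are $u\mapsto\{1+\pi^mu,\pi\}$ and $\{1+\pi^mu,w\}\mapsto u\dlog w$. Moreover $\{1+\pi^mu,1+\pi u'\}\in U^{m+1}$.

\begin{lemma}\label{lem:wild}
The class $A_L$ lies in $H^2(\cY',j_*\Gm)$.
\end{lemma}

\begin{proof}
We first show that $H^0(Y',\gr^m)=0$ if $0<m<pa$ and $p\nmid m$. Let $\widetilde\omega^1$ be the sheaf of logarithmic differentials of $Y'$ over $\FF$ with the trivial log structure. It is an extension of $\omega^1$ by $\OO\dlog\pi$. It is generated by the bilinear expressions $u\dlog w$. The relations are $\sum w_i\dlog w_i=\sum w'_i\dlog w'_i$, for sections $w_i,w_i'$ of the log structure with $\sum w_i=\sum w_i'$ in $\OO$ (see \cite[IV.1.2]{Ogu}). For such a section $w$, the Steinberg relation gives
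$$\{1+\pi^mw,w\}=-m\{1+\pi^mw,\pi\},$$
as $p$ is odd. In $\gr^m$, the right side is an additive function of the image of $w$ in $\OO$. Hence $u\dlog w\mapsto\{1+\pi^mu,w\}$ defines a surjection $\rho:\widetilde\omega^1\to\gr^m$. It kills the image of
$$\nabla:\OO\to\widetilde\omega^1,\qquad\nabla u=du+mu\dlog\pi .$$
By the second exact sequence above, a local section of $\ker\rho$ is congruent modulo $\nabla\OO$ to $u\dlog\pi$ with $u\in\OO^p$, and this equals $\nabla(u/m)$. Also, $\nabla u=0$ forces $u\in\OO^p$, and then $mu=0$. So
$$0\to\OO\xrightarrow{\nabla}\widetilde\omega^1\to\gr^m\to0$$
is exact. By \eqref{eq:van}, $H^0(Y',\widetilde\omega^1)=\FF\dlog\pi=\nabla\FF$ and $H^1(Y',\OO)=0$. Thus $H^0(Y',\gr^m)=0$.

Suppose that $A_L$ has nonzero image in $H^0(Y',R^2j_*\Gm)$. Some multiple of this image has order $p$. Tensoring it with a generator $\zeta$ of $\mu_p$ gives a nonzero section $\alpha$ of $M$. Let $m<pa$ be maximal with $\alpha\in H^0(Y',U^m)$. By the previous paragraph, $p\mid m$. Then $\gr^m$ is an extension of a subsheaf of $\omega^2$ by a subsheaf of $\omega^1$. By \eqref{eq:van}, and since $Y_0$ is reduced, $\alpha$ is nonzero in the stalk of $\gr^m$ at a geometric generic point of some component of $Y_0$.

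The stalk of $M$ at this point is $\Br(\mathcal K(\mu_p))[p]\otimes\mu_p$, where $\mathcal K$ is the fraction field of the corresponding strict henselization of $\cV\times_\cC\Spec\OO_K$. The extension $\mathcal K(\mu_p)/\mathcal K$ is totally ramified and cyclic, of degree $\varepsilon$ equal to the ramification index of $L/K$. So $\varepsilon\mid p-1$. Its group acts on $\pi$ modulo $\pi^2$ by a character $\theta$ of order $\varepsilon$ with values in $\FF_p^*$. The description by symbols shows that it acts on the stalk of $\gr^m$ by $\theta^m$. It acts on $\mu_p$ by $\theta^a$, because $\ord_L(\zeta-1)=a$. Since $A$ is defined over $K$, it acts on $\alpha$ by $\theta^a$. Hence $m/p\equiv m\equiv a\pmod\varepsilon$. This is impossible, since
$$0\leq m/p<a\leq\frac{\varepsilon e}{p-1}<\varepsilon.\qedhere$$
\end{proof}

Let $E$ run over the components of $Y'$. The exact sequence $0\to\Gm\to j_*\Gm\to\bigoplus_E\ZZ_E\to0$ now attaches to $A_L$ residues
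$$\chi_E\in H^2(E,\ZZ)\{p\}=H^1(E,\QQ_p/\ZZ_p),$$
which are unramified on the whole of $E$. By functoriality, if an $\OO_L$-point reduces to $P\in E$, then the invariant of $A_L$ at this point is $\chi_E(P)$. The strict transform of $D_i$ is smooth, proper and birational to $D_i$. So its residue comes from a class $\chi_i\in H^1(D_i,\QQ_p/\ZZ_p)$. The following relation does not involve $\nu$.

\begin{lemma}\label{lem:rel}
Let $\Gamma\subset D_i$ be an integral closed curve which lies in no other component of $Y_0$ and contains no point where three components meet. Let $\Gamma\cdot D_j$ be its intersection with the divisor $D_i\cap D_j$ of $D_i$. Then
$$\sum_{j\neq i}(\chi_j-\chi_i)(\Gamma\cdot D_j)=0.$$
\end{lemma}

\begin{proof}
Let $\Gamma'$ be an integral closed curve contained in exactly one component $E$ of $Y'$. We claim that
\begin{equation}\label{eq:rec}
\sum_{E'\neq E}(\chi_{E'}-\chi_E)(\Gamma'\cdot E')=0.
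\end{equation}
Let $\iota:\widetilde\Gamma\to\cY'$ be the normalization of $\Gamma'$. Let $j':\Gamma^\circ\to\widetilde\Gamma$ be the complement of the other components. The formula $w\mapsto\iota^*(w\pi^{-\ord_Ew})$ defines a map $\iota^{-1}j_*\Gm\to j'_*\Gm$. The image of $w$ has order
$$\sum_{E'\neq E}\ord_P(\iota^*E')\,(\ord_{E'}w-\ord_Ew)$$
at a closed point $P$. So $A_L$ maps to a class in $\Br(\Gamma^\circ)$ whose local invariants add up to the left side of \eqref{eq:rec}. The claim is the reciprocity law for the function field of $\Gamma'$.

Let $P$ be a closed point of $\Gamma\cap D_j$. Over a neighborhood of $P$ there is a chain of components $E_0,\dots,E_\nu$, where $E_0$ and $E_\nu$ are the strict transforms of $D_i$ and $D_j$. For $0<m<\nu$, the fiber of $E_m$ over $P$ is a projective line over the residue field of $P$. It meets $E_{m-1}$ and $E_{m+1}$ transversally, in one rational point each, and meets no other component. As the line is geometrically simply connected, $\chi_{E_m}$ takes a single value $u_m$ on its rational points. Put $u_0=\chi_i(P)$ and $u_\nu=\chi_j(P)$. For these lines, \eqref{eq:rec} reads $u_{m+1}-2u_m+u_{m-1}=0$. Therefore
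$$(\chi_j-\chi_i)(P)=\nu(u_1-u_0).$$
The required relation is thus $\nu$ times \eqref{eq:rec} for the strict transform of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Lemma \ref{lem:tame} we may assume $\ell=p$. As $p\nmid[L:K]$, it is enough to show $A_L(x)=A_L(y)$. If $Y_0$ is smooth, the only residue comes from $H^1(\FF,\QQ_p/\ZZ_p)$ and we are done.

Suppose that $Y_0$ is singular. A line bundle $\mathcal L$ on $S_i$ is represented by a divisor avoiding any given finite set of points. Hence Lemma \ref{lem:rel} gives
\begin{equation}\label{eq:bundle}
\sum_{j\neq i}(\chi_j-\chi_i)(\mathcal L|_{C_{ij}})=0.
\end{equation}
By c), the Picard scheme of $D_i$ is reduced and its N\'eron--Severi group has no $p$-torsion. So $\chi_i$ comes from $\Alb(D_i)$ (see \cite[Lemma 5]{KL}). By Lang's class field theory, its value on zero-cycles of degree $0$ factors through a homomorphism $\chi_i':\Alb(D_i)(\FF)\to\QQ_p/\ZZ_p$.

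Take $\mathcal L_i\in\Pic^0(S_i)(\FF)$ for all $i$, and add the relations \eqref{eq:bundle}. The result says that $\bigoplus\chi'_i$ vanishes on $\psi((\mathcal L_i)_i)$. The degree of $\psi$ is prime to $p$, so every $\chi_i'$ is zero. Thus $\chi_i(z)=u_i\deg z$ for some $u_i\in\QQ_p/\ZZ_p$.

Now \eqref{eq:bundle} with $\mathcal L=\OO(1)$ says that the linear form $(u_i)$ on $\ZZ^I$ kills the vectors \eqref{eq:lap}. By b) it kills $\ZZ^I_0$, so all $u_i$ are equal. The points $x,y$ reduce to smooth points of $Y_0$, where $\sigma$ is an isomorphism. Hence this common value is the invariant of both $A_L(x)$ and $A_L(y)$.
\end{proof}

\section{The fibration theorem and some unconditional results}\label{sec:global}

Let $X$ be a smooth, projective and geometrically integral variety over $k$. Let $f:X\to\PP^1_k$ have geometrically integral generic fiber, with $H^1(X_{\bar\eta},\QQ/\ZZ)=0$. Choose a dense open subset $U\subset\PP^1_k$ over which $f$ is smooth, and a closed subscheme $Z\subset X_U=f^{-1}(U)$ which is finite \'etale over $U$, of degree $\delta\geq1$.

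We apply the semistable reduction theorem \cite{KKMS} over $\bar k$ and descend to a finite extension of $k$. This gives a finite surjective morphism of $k$-curves $C\to\PP^1_k$, a family $g:V\to C$ as in \S\ref{sec:local}, and a $C$-morphism $V\to X\times_{\PP^1}C$ which is an isomorphism above $U$. We choose $C$ so that $Z$ becomes a union of $\delta$ sections. Since $V$ is smooth, these extend to sections of $g$ which lie in its smooth locus.

Let $X^\circ\subset X$ be the complement of the image of the non-smooth locus of $g$. It contains $X_U$, and its complement has codimension $\geq2$.

\begin{prop}\label{prop:control}
Let $(x_v)\in X^\circ(\A_k)$, with $f(x_v)\in U(k_v)$ for all $v$. There exist an open neighborhood $\cN$ of $(x_v)$ in $X^\circ(\A_k)$, a dense open subset $U'\subset U$, a finite subgroup $B\subset\Br(X_{U'})$ and a Hilbert subset $H'\subset U'$ such that
$$\cN\cap X_c(\A_k)^B=\cN\cap X_c(\A_k)^{\Br(X_c)}\qquad\text{for all }c\in H'(k).$$
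\end{prop}

The next two lemmas treat a fixed prime $\ell$. The third treats a fixed place.

\begin{lemma}\label{lem:div}
Let $Y$ be a smooth, projective and geometrically integral variety over a finite extension $K$ of $\QQ_p$, with $H^1(\overline Y,\QQ_\ell)=0$. Every divisible subgroup of $H^2(Y,\QQ_\ell/\ZZ_\ell(1))$ vanishes on the zero-cycles of degree $0$.
\end{lemma}

\begin{proof}
The groups $H^i(Y,\ZZ_\ell(1))$ are finitely generated over $\ZZ_\ell$. So the maximal divisible subgroup is the image of $H^2(Y,\QQ_\ell(1))$. Let $\alpha$ be in the latter group, and let $z$ be a zero-cycle of degree $0$. We may assume $\dim Y\geq1$. By Bertini's theorem, $z$ lies on a smooth geometrically connected curve $\Gamma\subset Y$, with Jacobian $J$.

The class $c_1(\OO(1))$ vanishes on zero-cycles. Subtracting a multiple of it, we may assume that $\alpha$ vanishes on $\overline\Gamma$. Then $\alpha|_\Gamma$ defines a class $\xi\in H^1(K,V_\ell J)$, where $V_\ell J=H^1(\overline\Gamma,\QQ_\ell(1))$. We have $\alpha(z)=\pm\,\xi\cup\kappa(z)$, where $\kappa:J(K)\to H^1(K,V_\ell J)$ is the Kummer map. If $\ell\neq p$, then $\kappa=0$, because $J(K)$ has a pro-$p$ subgroup of finite index.

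Let $\ell=p$. Since $H^1(\overline Y,\QQ_p)=0$, there is an exact sequence
$$0\to V_pJ\to H^2_c(\overline Y\setminus\overline\Gamma,\QQ_p(1))\to H^2(\overline Y,\QQ_p(1))\to H^2(\overline\Gamma,\QQ_p(1)).$$
Up to sign, $\xi$ is the boundary of the invariant class $\alpha|_{\overline Y}$ (see \cite[Lemma 9.5]{Jan}). The second term is a de Rham representation \cite{Kis}. So $\xi$ is the class of a de Rham extension of $\QQ_p$ by $V_pJ$, that is, $\xi\in H^1_g(K,V_pJ)$. By \cite[Proposition 3.8, Example 3.11]{BK90}, the group $H^1_g$ is orthogonal to $H^1_e$, and $H^1_e$ contains $\kappa(J(K))$. Hence $\alpha(z)=0$.
\end{proof}

\begin{lemma}\label{lem:ell}
For each prime $\ell$ there are a dense open subset $U_\ell\subset U$, a finite subgroup $B_\ell\subset\Br(X_{U_\ell})\{\ell\}$ and a Hilbert subset $H_\ell\subset U_\ell$ such that $X_c(\A_k)^{B_\ell}=X_c(\A_k)^{\Br(X_c)\{\ell\}}$ for all $c\in H_\ell(k)$.
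\end{lemma}

\begin{proof}
Put $\Lambda=\QQ_\ell/\ZZ_\ell(1)$. Let $c$ be $\eta$ or a rational point of $U$. Let $Q_c$ be the group of Galois invariants of $H^2(\overline X_c,\Lambda)$. Both $H^3(k,\Gm)$ and $H^3(k(t),\Gm)$ vanish (see \cite[\S3.5]{Har94}). So the Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{eq:HS}
\Br(k(c))\{\ell\}\to H^2(X_c,\Lambda)\to Q_c\to0.
\end{equation}
The group $Q_\eta$ is the sum of a divisible group and a finite group. Lift generators of the finite group to $H^2(X_{U_\ell},\Lambda)$, for a small enough $U_\ell$. Let $B_\ell$ be generated by their images in the Brauer group.

The image $G$ of $\pi_1(U_\ell)$ in the automorphism group of $H^2(X_{\bar\eta},\Lambda)$ is a compact $\ell$-adic Lie group. Its Frattini subgroup is open, so there is a Hilbert subset $H_\ell$ at whose rational points the decomposition group is all of $G$ \cite[\S10.6]{Ser}. Fix $c\in H_\ell(k)$. Then $Q_c=Q_\eta$. Let $Q'$ be the maximal divisible subgroup of $Q_c$, and let $P\subset H^2(X_c,\Lambda)$ be its inverse image. By the Kummer sequence, $B_\ell$ and the image of $P$ generate $\Br(X_c)\{\ell\}$.

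It remains to show that $P$ is orthogonal to every $(y_v)\in X_c(\A_k)$. We claim that $P$ vanishes on the zero-cycle $\delta y_v-Z_c$ for each $v$. If $v$ is finite, then $P$ and $\Br(k_v)\{\ell\}$ generate a divisible subgroup of $H^2(X_c\otimes k_v,\Lambda)$, by \eqref{eq:HS}, and Lemma \ref{lem:div} applies. If $v$ is archimedean, the evaluation factors through a homomorphism from $Q'$ to a finite group, so it is zero.

By the claim and the reciprocity law, the map $\alpha\mapsto\sum_v\inv_v\alpha(y_v)$ on $P$ is killed by $\delta$. It factors through the divisible group $Q'$, so it vanishes.
\end{proof}

\begin{lemma}\label{lem:place}
Let $T$ be a smooth variety over $k_v$, and let $Y\to T$ be smooth and projective with geometrically connected fibers. Let $Z_1,Z_2\subset Y$ be closed subschemes, finite \'etale over $T$ of degrees $\delta_1,\delta_2$. For each $t_0\in T(k_v)$ there is an integer $N_v\geq 1$ such that, for all $t\in T(k_v)$ in a neighborhood of $t_0$, every class in $\Br(Y_t)$ of order prime to $N_v$ vanishes on $\delta_2Z_{1,t}-\delta_1Z_{2,t}$.
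\end{lemma}

\begin{proof}
If $v$ is archimedean, take $N_v=2$. Let $v\mid p$. We may assume that the fibers have positive dimension, and we may shrink $T$ around $t_0$. A general linear section gives a third finite \'etale subscheme disjoint from $Z_1$ and $Z_2$. Comparing both with it, we reduce to the case $Z_1\cap Z_2=\emptyset$.

Choose a smooth curve in $Y_{t_0}$ through $Z_{1,t_0}\cup Z_{2,t_0}$, cut out by hypersurfaces of large degree. Extend their equations to equations vanishing on $Z_1\cup Z_2$. We get a smooth projective relative curve $\Gamma\subset Y$ with geometrically connected fibers, containing $Z_1\cup Z_2$. Let $J\to T$ be its Jacobian.

Near the origin of $J_{t_0}$, multiplication by $p$ has the form $(t,u)\mapsto(t,pu+O(|u|^2))$ in analytic coordinates. So this origin has an open neighborhood $\mathcal G\subset J(k_v)$ in which $p^mu\to0$ for every $u$. As $J_{t_0}(k_v)$ is a compact $p$-adic Lie group, $N_vJ_{t_0}(k_v)\subset\mathcal G$ for some multiple $N_v$ of $p$. By properness, $N_vJ_t(k_v)\subset\mathcal G$ for all $t$ near $t_0$.

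Let $\ell\nmid N_v$. For these $t$, the group $J_t(k_v)$ has no $\ell$-torsion. Its subgroup of finite index $\Pic^0(\Gamma_t)$ is therefore $\ell$-divisible. So $\Br(Y_t)\{\ell\}$ vanishes on every zero-cycle of degree $0$ on $\Gamma_t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:control}]
Let $e$ be the degree of $C\to\PP^1_k$, and let $N$ be given by Proposition \ref{prop:local}. Enlarge $N$ so that it is divisible by $e!$, by $\delta$ and by the discriminant of $k$. We may assume that all the morphisms above extend to projective models over $\OO_k[1/N]$. We may also assume that the smooth locus of $\cV\to\cC$ contains the $\delta$ sections and the inverse image of a model $\mathcal X^\circ$ of $X^\circ$.

Let $S$ be a finite set of places, containing the archimedean places and those dividing $N$, such that $x_v\in\mathcal X^\circ(\OO_v)$ for $v\notin S$. For $v\in S$, apply Lemma \ref{lem:place} at $x_v$ to $X_U\times_UX_U\to X_U$, with the diagonal and the pullback of $Z$. This gives an integer $N_v$ and an open neighborhood $\cN_v\subset X_U(k_v)$ of $x_v$. Put
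$$\cN=\prod_{v\in S}\cN_v\times\prod_{v\notin S}\mathcal X^\circ(\OO_v),\qquad N'=N\prod_{v\in S}N_v.$$

Let $c\in U(k)$ and $(y_v)\in\cN\cap X_c(\A_k)$, and let $A\in\Br(X_c)$ have order prime to $N'$. We claim that
$$\delta A(y_v)=A(Z_c)\quad\text{in }\Br(k_v)\text{ for all }v.$$
For $v\in S$, this holds by the choice of $\cN_v$. For $v\notin S$, choose $b\in C(K)$ above $c$ with $[K:k_v]\leq e$. Then $V_b=X_c\otimes K$. The point $y_v$ and the $\delta$ rational points of $Z_c\otimes K$ all reduce to smooth points of $g$. By Proposition \ref{prop:local}, the equality holds in $\Br(K)$. It holds in $\Br(k_v)$ because $[K:k_v]$ is prime to the order of $A$.

Since $A(Z_c)\in\Br(k)$ and $\delta$ is prime to the order of $A$, the reciprocity law gives $\sum_v\inv_vA(y_v)=0$. So only the primes $\ell\mid N'$ matter. For these we use Lemma \ref{lem:ell}, and we take $U'=\bigcap U_\ell$, $B=\sum B_\ell$ and $H'=\bigcap H_\ell$.
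\end{proof}

\begin{lemma}\label{lem:open}
Let $Y$ be a smooth, projective and geometrically integral variety over $k$. Let $Y\to\PP^r_k$ be dominant, with geometrically integral generic fiber and $H^1(Y_{\bar\eta},\QQ/\ZZ)=0$. Assume that the fiber over each point of codimension $1$ has a component of multiplicity $1$. Then $H^1(\overline Y,\QQ/\ZZ)=0$, and $Y(\A_k)^{\Br(Y)}$ is open in $Y(\A_k)$.
\end{lemma}

\begin{proof}
A cyclic \'etale cover of $\overline Y$ splits on $Y_{\bar\eta}$. So it comes generically from a cyclic cover of $\PP^r_{\bar k}$. The components of multiplicity $1$ force this cover to be unramified in codimension $1$, hence trivial.

We may therefore apply Proposition \ref{prop:control} to the projection $Y\times\PP^1\to\PP^1$. Here we can take $U=\PP^1$ and $C$ a constant field extension, so that no closed subset is removed. Let $y\in Y(\A_k)^{\Br(Y)}$. At the point $(y,0)$ we obtain $B$, $H'$ and a neighborhood, which we shrink to a product $\cN_1\times\cN_2$. Hilbert subsets satisfy weak approximation \cite{Eke}, so there is $c\in H'(k)\cap\cN_2$. Restrict $B$ to $Y\times\{c\}$. Then $\cN_1\cap Y(\A_k)^B$ is an open neighborhood of $y$ contained in $Y(\A_k)^{\Br(Y)}$.
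\end{proof}

The arithmetic input is the following property of $f$.

\begin{propF}
Let $X'\subset X$ be any open subset whose complement has codimension $\geq2$. Let $U'\subset\PP^1_k$ be any dense open subset with $X_{U'}\subset X'$, and let $B\subset\Br(X_{U'})$ be any finite subgroup. Then $X'(\A_k)^{\Br(X')}$ lies in the closure of $\bigcup_{c\in U'(k)}X_c(\A_k)^B$ for the adelic topology of $X'(\A_k)$.
\end{propF}

Assume that every fiber of $f$ has a component of multiplicity $1$. The fibration $X'\to\PP^1_k$ has the same pairs $(P_i,L_i)$ as $f$. The known fibration theorems for a finite group $B$ require neither properness nor any condition on the cohomology of the fibers. Applied to $X'$, they give the following.
\begin{itemize}
\item Property $(\mathrm F)$ holds under condition i) of Theorem \ref{thm:main} \cite[Proposition 2.1]{Wei}, and under condition ii) \cite[Proposition 3.2]{Wei}. See \cite[\S4, \S6]{HWW} for the published treatment.
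\item More generally, it holds if Conjecture $\mathrm F_+$ holds for the pairs $(P_i,L_i)$ and all values of its other parameters \cite[Theorem 4.1]{HWW}.
\item That conjecture is known in the four cases of Theorem \ref{thm:uncond} \cite[\S6]{HWW}. Case (3) rests on \cite{Mat} and case (4) on \cite{HBM}.
\end{itemize}

\begin{theorem}\label{thm:F}
Let $X$ be a smooth, projective and geometrically integral variety over $k$. Let $f:X\to\PP^1_k$ be a dominant morphism with geometrically integral generic fiber. Assume that:
\begin{enumerate}[(1)]
\item $H^1(X_{\bar\eta},\QQ/\ZZ)=0$;
\item every fiber has a component of multiplicity $1$;
\item $f$ has Property $(\mathrm F)$.
\end{enumerate}
Then \eqref{eq:dense} holds for every Hilbert subset $H\subset\PP^1_k$.
\end{theorem}

\begin{proof}
Let $\Omega$ be a nonempty open subset of $X(\A_k)^{\Br(X)}$. By Lemma \ref{lem:open} it is open in $X(\A_k)$. By the implicit function theorem and the Lang--Weil estimates, it contains a point $(x_v)$ of $X_U(\A_k)$. Let $\cN,U',B,H'$ be given by Proposition \ref{prop:control} at this point. We may assume $\cN\subset\Omega$.

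Membership of $c$ in $H\cap H'$ can be forced by prescribing the reduction of $c$, in a model of $U'$, at finitely many places of arbitrarily large norm (\cite{Eke}, \cite[Proposition 3.2.1]{Har94}). At such places the fibers have integral points, by Lang--Weil and Hensel's lemma. So there is a nonempty open subset $\cN'\subset\cN$ such that every $c\in U'(k)$ with $X_c(\A_k)\cap\cN'\neq\emptyset$ lies in $H\cap H'$.

By purity, $\Br(X^\circ)=\Br(X)$. Hence $\cN'\subset X^\circ(\A_k)^{\Br(X^\circ)}$. Property $(\mathrm F)$ gives $c\in U'(k)$ and a point of $\cN'\cap X_c(\A_k)^B$. Then $c\in H\cap H'$, and by Proposition \ref{prop:control} this point lies in $\Omega\cap X_c(\A_k)^{\Br(X_c)}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:uncond}]
Choose a birational morphism $X_1\to X$ with $X_1$ smooth and projective. The fibration $X_1\to\PP^1_k$ has the same non-split points \cite[\S1]{Sko96}. Taking strict transforms, we see that it satisfies the same assumptions with the same $L_i$. So Theorem \ref{thm:F} applies to $X_1$. We have $\Br(X_1)=\Br(X)$. Each map $X_1(k_v)\to X(k_v)$ has compact dense image, so it is surjective. Thus \eqref{eq:dense} for $X_1$ implies \eqref{eq:dense} for $X$. The assertion on rational points follows by approximating in a fiber.
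\end{proof}

\begin{cor}\label{cor:Pn}
Let $f:Y\to\PP^r_k$ be as in Lemma \ref{lem:open}. Let $\Delta$ be the reduced divisor whose generic points are the points of codimension $1$ with non-split fiber. Assume one of the following:
\begin{enumerate}[(1)]
\item $\deg\Delta\leq2$;
\item $k=\QQ$ and $\Delta$ is a union of hyperplanes defined over $\QQ$;
\item Schinzel's hypothesis holds, and above each generic point $\xi$ of $\Delta$ there is a component $D$ of multiplicity $1$ such that the algebraic closure of $k(\xi)$ in $k(D)$ is cyclic over $k(\xi)$.
\end{enumerate}
Then $\bigcup_{c\in H(k)}Y_c(\A_k)^{\Br(Y_c)}$ is dense in $Y(\A_k)^{\Br(Y)}$ for every Hilbert subset $H\subset\PP^r_k$.
\end{cor}

\begin{proof}
We use induction on $r$, the case $r=1$ being proved. Blow up the inverse image of a general linear subspace of codimension $2$. This gives a smooth projective variety fibered over a pencil of hyperplanes $\Pi$, with fibers $Y_\Pi=f^{-1}(\Pi)$. Every $\Pi$ in the pencil meets the open set over which $f$ is smooth, so every $Y_\Pi$ is split.

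By Bertini's theorem, for all but finitely many $\Pi$ the variety $Y_\Pi$ is smooth, and $\Pi$ meets each divisor over which $f$ is not smooth generically transversally, at general points. So $Y_\Pi\to\Pi$ satisfies the assumptions of the corollary. In particular $H^1(\overline Y_\Pi,\QQ/\ZZ)=0$, by Lemma \ref{lem:open}. For $\Pi$ in a Hilbert subset of the pencil, $H\cap\Pi$ is a Hilbert subset of $\Pi$. We apply Theorem \ref{thm:uncond}(1) to the pencil, and then the induction hypothesis to $Y_\Pi\to\Pi$.
\end{proof}

\section{A counterexample with fundamental group of order two}\label{sec:counter}

We prove Theorem \ref{thm:counter}. As in \cite{Sko99}, the variety is the quotient of a product by a free involution. Put
$$P_1=(t-1)^3-512t,\qquad P_2=P_1-t,\qquad P=P_1P_2.$$
Both cubics are monic, take the value $-1$ at $0$, and do not vanish at $\pm1$. So they are irreducible over $\QQ$, and their roots $\theta_1,\theta_2$ are units of norm $1$.

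Let $Y\to\PP^1_\QQ$ be the fiber product of the standard smooth projective models of the conic bundle and the quadric bundle
\begin{equation}\label{eq:Y}
y^2-tz^2=P(t)w^2,\qquad u_1^2+u_2^2+u_3^2+u_4^2+(t+1)(t+2)u_0^2=0.
\end{equation}
The first degenerates at $0$, $\infty$ and the roots of $P$. The second degenerates at $-1$ and $-2$. These sets are disjoint, so $Y$ is smooth. The fiber at $t=1$ has points over every $\QQ_p$, and the fiber at $t=-3/2$ has real points. Thus $Y(\A_\QQ)\neq\emptyset$.

\begin{lemma}\label{lem:Y}
We have $Y_c(\A_\QQ)=\emptyset$ for every $c\in\PP^1(\QQ)$.
\end{lemma}

\begin{proof}
Suppose that $Y_c(\A_\QQ)\neq\emptyset$. The second equation in \eqref{eq:Y} gives $-2\leq c\leq-1$. The first gives $(c,P(c))_p=0$ for all $p$, with Hilbert symbols written additively. Put $\theta=\theta_1$. For a place $p$ of $\QQ$, let $s_p$ be the sum of the symbols $(\theta,c-\theta)$ over the places of $\QQ(\theta)$ above $p$.

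From $(\theta-1)^3=512\theta$ we get $\theta\equiv1\pmod 8$. So $\theta$ is a square at every place above $2$, and $s_2=0$.

Let $p$ be odd. If $\ord_pc>0$, then $\theta$ and $c-\theta$ are units, so $s_p=0$. If $\ord_pc<0$, then $(c-\theta)/c$ is a square above $p$, so $s_p=(N\theta,c)_p=0$. Let $\ord_pc=0$. At each place above $p$, either $c-\theta$ is a unit or $\theta/c$ is a square. In both cases $(\theta,c-\theta)=(c,c-\theta)$. Hence $s_p=(c,P_1(c))_p=(c,P_2(c))_p$. As $P_1(c)-P_2(c)=c$, one of the $P_i(c)$ is a unit, and again $s_p=0$.

Finally, $P_1$ is positive on $[-2,-1]$ and negative at $0$. So it has one root in each of $(-\infty,-2)$, $(-1,0)$ and $(0,\infty)$. Only for the second are $\theta$ and $c-\theta$ both negative. Thus $s_\infty=1/2$, which contradicts the reciprocity law.
\end{proof}

Let $\widetilde E\subset\PP^5_\QQ$ be the surface
$$a_1^2=b_1^2+b_2^2+b_3^2,\qquad a_2^2=b_1^2+2b_2^2+3b_3^2,\qquad a_3^2=b_1^2+3b_2^2+6b_3^2.$$
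The matrix of the right sides has determinant $1$, and all its minors are nonzero. So $\widetilde E$ is a K3 surface, the involution $(a,b)\mapsto(-a,b)$ is free, and the quotient $E$ is an Enriques surface. The point $a=(1,1,1)$, $b=(1,0,0)$ lies in $\widetilde E(\QQ)$.

\begin{lemma}\label{lem:E}
No nontrivial quadratic twist of $\widetilde E\to E$ has an adelic point.
\end{lemma}

\begin{proof}
The twist by a squarefree integer $m$ is obtained by multiplying the right sides by $m$. If $m<0$, it has no real point. Let $p\mid m$, and take a solution in $\ZZ_p$. Then $p$ divides every $a_i$, hence the three forms in $b$, hence every $b_i$. So there is no primitive solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $X$ be the quotient of $Y\times\widetilde E$ by the free involution $z\mapsto-z$, $a\mapsto-a$. It has projections $f:X\to\PP^1_\QQ$ and $q:X\to E$.

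All the quadrics in \eqref{eq:Y} are geometrically integral. Over a root of $P$, the involution exchanges the two lines of the conic, so the fiber of $f$ is geometrically integral. Over $0$ and $\infty$, the two lines are defined over $\QQ$ and stable, since $P$ is monic and $P(0)=1$. This proves (1).

The \'etale double cover $Y_{\bar\eta}\times\widetilde E$ of $X_{\bar\eta}$ is simply connected. The map $X_{\bar\eta}\to E_{\bar\eta}$ is smooth with rational fibers. This proves (2).

Suppose that a smooth fiber $X_c$ has an adelic point orthogonal to $\Br(X_c)$. By descent theory \cite[\S6.1]{Sko01}, some quadratic twist of $Y_c\times\widetilde E\to X_c$ has an adelic point. The twist is trivial by Lemma \ref{lem:E}, and this contradicts Lemma \ref{lem:Y}. So (3) holds. A rational point of $X$ also lifts to a twist, so $X(\QQ)=\emptyset$ for the same reason.

We next show that $\Br(X)=q^*\Br(E)$. Put $K=\QQ(E)$ and write $\QQ(\widetilde E)=K(\sqrt\tau)$. The generic fiber $X_K$ of $q$ is given by \eqref{eq:Y} with $tz^2$ replaced by $\tau tz^2$. The generic fiber of $X_K\to\PP^1_K$ is the product of a conic and a quadric threefold, so its Brauer group comes from $\Br(K(t))$.

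Let $\gamma\in\Br(K(t))$ become unramified on $X_K$. Its residues vanish at the points with split fiber. At $P_i=0$ its residue is the square class of $(\tau\theta_i)^{\epsilon_i}$, for some $\epsilon_i\in\{0,1\}$. The norm of $\tau\theta_i$ is $\tau^3$, which is not a square in $K$. So Faddeev's reciprocity law gives $\epsilon_1=\epsilon_2$. Then $\gamma-\epsilon_1(\tau t,P)$ has no residues and lies in $\Br(K)$. The class $(\tau t,P)$ vanishes on the conic. Hence $\Br(X_K)$ comes from $\Br(K)$. Since $q$ is smooth with geometrically integral fibers, a class of $\Br(K)$ which becomes unramified on $X$ lies in $\Br(E)$.

It follows that every adelic point of $X$ above a rational point of $E$ is orthogonal to $\Br(X)$. The fiber of $q$ above the image of a point of $\widetilde E(\QQ)$ is isomorphic to $Y$, and $Y(\A_\QQ)\neq\emptyset$. This proves (4).
\end{proof}

\end{document}
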